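\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
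\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\trv}{\mathrm{tr}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\aug}{\mathrm{aug}}
\newcommand{\Hyp}{\textup{(\textbf{Im})}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\res}{res}

\begin{document}

\title[One-cycles on arithmetic products of elliptic curves]{The integral Tate conjecture for one-cycles on arithmetic products of elliptic curves}
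\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E_1,\dots,E_d$ be elliptic curves over $\QQ$ and $p$ an odd prime at which their residual Galois representations are large and pairwise independent. Let $\cX$ be the smooth model of $E_1\times\dots\times E_d$ over a ring of $S$-integers. We show that the locally algebraic classes in $H^{2d}(\cX,\Zp(d))$, modulo the classes of one-cycles, form the sum of the $p$-adic Tate modules of the Tate--Shafarevich groups of the $E_i$. So the arithmetic integral Tate conjecture for one-cycles holds for $\cX$ when each $E_i$ has analytic rank at most one. For the Kummer K3 surface of $E_1\times E_2$ we prove it with no condition on ranks. The curves may have any reduction at $p$.

The cycles are built from points over ring class fields of an auxiliary CM field. The proof combines the theorem of Cornut and Vatsal with rank lowering for Selmer groups.
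\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The integral Tate conjecture for one-cycles predicts that, on a smooth projective variety of dimension $d+1$ over a finite field, every class in $H^{2d}(\Zp(d))$ is a $\Zp$-linear combination of classes of curves. The question makes equally good sense for schemes flat over $\ZZ$. It goes back to Saito's study of arithmetic schemes \cite{Sa89}, and it lies behind the local-global conjectures for zero-cycles (cf.~\cite{CT99}). This article treats products of elliptic curves over $\QQ$ and the associated Kummer surfaces.

Let $p$ be an odd prime, $S$ a finite set of primes containing $p$, and $U=\Spec\ZZ[1/S]$. Let $\cX\to U$ be smooth and projective, with geometrically connected fibres of dimension $d$. Write $H_\alg(\cX)$ for the image of the cycle class map
\[
\CH_1(\cX)\otimes\Zp\longrightarrow H^{2d}(\cX,\Zp(d)).
\]
Since the fibres above $S$ have been removed, there is a necessary condition for algebraicity at each $v\in S$. Call a class \emph{locally algebraic} if, for every $v\in S$, its restriction to $\cX_{\QQ_v}$ comes from $\CH_0(\cX_{\QQ_v})\otimes\Zp$. Write $H_\loc(\cX)$ for the group of such classes.

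\subsection{Main results}

\subsubsection{The conjecture}
We use the following form of the problem.

\begin{conj}[arithmetic integral Tate conjecture for one-cycles]\label{conj}
We have $H_\alg(\cX)=H_\loc(\cX)$.
\end{conj}

For an elliptic curve $E$, this is equivalent to the finiteness of $\Sha(E)[p^\infty]$. For $d\geq2$, there is a further contribution from the Galois cohomology of $H^{2d-2}(\cX_{\overline\QQ},\Zp(d))$ in degree two. It is our main concern.

\subsubsection{Results}
Let $E_1,\dots,E_d$ be elliptic curves over $\QQ$ with good reduction outside $S$, and $\cE_i$ their smooth models over $U$. We impose the following hypothesis:
\begin{itemize}
\item[\Hyp] For $i\neq j$, the image of $G_\QQ$ in $\Aut(E_i[p])\times\Aut(E_j[p])$ contains $\mathrm{SL}_2(\FF_p)\times\mathrm{SL}_2(\FF_p)$.
\end{itemize}
If the curves are non-CM and pairwise non-isogenous over $\overline\QQ$, it holds for all but finitely many $p$, by \cite{Se72} and Faltings' isogeny theorem. For a density one set of pairs of curves, it holds for every odd $p$ \cite{Jo13}.

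\begin{theorem}\label{thm:main}
Suppose that \Hyp{} holds, and put $\cX=\cE_1\times_U\dots\times_U\cE_d$. Then there is a natural isomorphism
\[
H_\loc(\cX)/H_\alg(\cX)\simeq\bigoplus_{i=1}^d T_p\Sha(E_i).
\]
Hence Conjecture~\ref{conj} holds for $\cX$ if and only if every $\Sha(E_i)[p^\infty]$ is finite.
\end{theorem}

\begin{corollary}
Suppose that \Hyp{} holds and that $\mathrm{ord}_{s=1}L(E_i,s)\leq1$ for all $i$. Then Conjecture~\ref{conj} holds for $\cX$.
\end{corollary}
\begin{proof}
Each $\Sha(E_i)$ is finite by Gross--Zagier and Kolyvagin \cite{GZ86,Ko90}.
\end{proof}

On the Kummer surface the Tate--Shafarevich groups disappear.

\begin{theorem}\label{thm:K3}
Suppose that $d=2$, that $2\in S$ and that \Hyp{} holds. Let $\cY\to U$ be the Kummer K3 surface of $\cE_1\times_U\cE_2$. Then Conjecture~\ref{conj} holds for $\cY$.
\end{theorem}

Both theorems come from a local-global principle for symbols. Put $T_i=T_pE_i$ and $\TT=T_1\otimes T_2$, and let $\delta$ denote the Kummer maps. For a number field $k$, put $U_k=\Spec\cO_k[1/S]$. Let $\cA(k)\subset H^2(U_k,\TT)$ be the $\Zp$-span of the classes
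\[
\Tr_{L/k}(\delta P\cup\delta Q),\qquad [L:k]<\infty,\quad P\in E_1(L),\quad Q\in E_2(L).
\]
Here $\Tr_{L/k}$ is the trace along the finite flat map $U_L\to U_k$, which may be ramified. Define $\cA(\QQ_v)\subset H^2(\QQ_v,\TT)$ in the same way.

\begin{theorem}\label{thm:symbol}
Suppose that $d=2$ and that \Hyp{} holds. A class $\xi\in H^2(U,\TT)$ lies in $\cA(\QQ)$ if and only if $\xi_v\in\cA(\QQ_v)$ for every $v\in S$.
\end{theorem}

\begin{remark}
In particular, every locally trivial class in $H^2(U,\TT)$ is algebraic. By global duality, these classes form the Pontryagin dual of the strict Selmer group of $\Hom(T_1,E_2[p^\infty])$ over $U$. We do not assume that this group is finite.
\end{remark}

\subsection{Strategy}
A curve in the fibre at $\ell$ contributes to $H^2(U,\TT)$ only if $E_1$ and $E_2$ become isogenous over $\FF_\ell$. Such primes cannot be produced by the Chebotarev theorem, so we use horizontal cycles instead. The difficulty is to find points on both curves over one field while controlling their cup product.

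We first pass to a totally real field $F$ over which the given local symbols are defined. We then twist by a dihedral representation attached to a CM extension $K/F$. The theorem of Cornut and Vatsal \cite{CV07} lets us choose the twist so that both curves have a non-zero Heegner point.

Next, we change local conditions at auxiliary primes until each of the two Selmer groups modulo $p^N$ is cyclic. We call the generators \emph{core classes}. By \Hyp, the primes used for one curve can be made invisible to the other. Over a suitable cyclic $p$-extension of $K$ ramified at all these primes, Heegner points show that a piece of each Mordell--Weil group is free of rank one over a quotient of the group ring. Its generator specializes to the core class. It follows that the cup product of any two core classes is algebraic.

Finally, a duality argument shows that these cup products span all the required classes. No main conjecture and no control of the $p$-divisibility of Heegner points is needed, which is why any reduction at $p$ is allowed.

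\subsection{Related works}
Over finite fields we refer to \cite{Sc98,CT99}, and to \cite{SS26,TX26} for recent progress. Over number fields, the fibration method \cite{HW16} handles zero-cycles on many rationally connected fibrations, but little is known for surfaces of positive geometric genus. Langer and Saito \cite{LS96} study the self-product of an elliptic curve, where graphs of Frobenius provide vertical cycles. Gazaki--Koutsianas \cite{GK24} and Wills \cite{Wi25} lift certain local zero-cycles to global ones on self-products of CM curves. The description of zero-cycles on products by symbols is due to Raskind and Spiess \cite{RS00}. We know of no earlier proof of Conjecture~\ref{conj} for products of non-isogenous curves or for their Kummer surfaces. Theorem~\ref{thm:symbol} is an elliptic counterpart of Tate's theorem on $K_2$ \cite{Ta76} (see also \cite{MS03}).

Several ingredients of the method are borrowed. Transverse local conditions and core vertices come from Mazur--Rubin \cite{MR04} and Howard \cite{Ho04,Ho06}, and rank lowering is central to Zhang's work \cite{Zh14}. The comparison of Selmer groups with those of cyclic twists follows \cite{MR07}. \c{C}iperiani and Wiles \cite{CW08} used the theorem of Cornut and Vatsal to realize cohomology classes by points over ring class fields. Deducing non-vanishing for tame characters from norm relations is in the spirit of Kriz--Nordentoft \cite{KN23}.

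\subsubsection{Horizon}
We do not treat $p=2$, nor primes at which \Hyp{} fails. In particular, self-products are excluded. For them, one would need to separate two copies of the same Selmer group, which our auxiliary primes cannot do.

\subsection{Organization}
Section~\ref{sec:not} fixes the auxiliary fields and the twist, and section~\ref{sec:sel} introduces the Selmer groups. Section~\ref{sec:heeg} shows that cup products of core classes are algebraic. Section~\ref{sec:span} determines their span and proves Theorem~\ref{thm:symbol}. Section~\ref{sec:cyc} deduces Theorems~\ref{thm:main} and~\ref{thm:K3}.

\section{Notation and auxiliary data}\label{sec:not}

Until the end of \S\ref{sec:span}, we assume that $d=2$ and that \Hyp{} holds. The `only if' part of Theorem~\ref{thm:symbol} is clear. So fix $\xi\in H^2(U,\TT)$ with $\xi_v\in\cA(\QQ_v)$ for all $v\in S$.

\subsection{The fields $F$ and $K$}\label{ss:fields}
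Over a local field, the image of $\delta$ is a $\Zp$-module. We may therefore write
\begin{equation}\label{eq:local}
\xi_v=\Tr_{D_v/\QQ_v}(\delta P_v\cup\delta Q_v),\qquad P_v\in E_1(D_v),\quad Q_v\in E_2(D_v),
\end{equation}
where $D_v$ is a finite \'etale $\QQ_v$-algebra. After adding copies of $\QQ_v$, we may assume that all the $D_v$ have the same degree $n$, with $p\nmid 2n+3$. Let $\QQ_{v^2}$ be the unramified quadratic extension of $\QQ_v$, and fix a prime $q\notin S$.

By weak approximation and Krasner's lemma, there is a totally real field $F$ of degree $2n+3$, totally ramified at $q$, such that
\begin{equation}\label{eq:F}
F\otimes\QQ_v\simeq\QQ_v\times\QQ_{v^2}\times D_v\times D_v\qquad(v\in S).
\end{equation}
We also write $S$ for the set of primes of $F$ above $S$. Choose a totally imaginary quadratic extension $K/F$ which is inert at every prime of $S$ and ramified above $q$. Then $K/\QQ$ is totally ramified at $q$. Hence $K$ is linearly disjoint from $\QQ(E_1[p^\infty],E_2[p^\infty])$. In particular, $\mu_p\not\subset K$ and $E_i(K^{\mathrm{ab}})[p]=0$.

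For an ideal $\fc$ of $F$, let $K[\fc]$ be the class field of $K^\times\widehat F^\times\widehat\cO_\fc^\times$, where $\cO_\fc=\cO_F+\fc\cO_K$. An inert prime not dividing $\fc$ splits completely in $K[\fc]/K$. We identify a finite set $\fm$ of inert primes with its product, and write $\lambda$ for the prime of $K$ above an inert prime $\ell$. If $\fm$ is prime to $\fc$, there is a surjection
\begin{equation}\label{eq:rcf}
\prod_{\ell\in\fm}\FF_\lambda^\times/\FF_\ell^\times\longrightarrow\Gal(K[\fc\fm]/K[\fc])
\end{equation}
which maps each factor onto the inertia group at $\lambda$. Its kernel has order dividing $\#\mu(K)$, which is prime to $p$.

\subsection{The character $\eta$}
By \Hyp{} and the Chebotarev theorem, there is a prime $\fr$ of $F$ with the following properties. It has degree one and lies above a prime $r>p+1$ which is outside $S$ and unramified in $K$. Its Frobenius has determinant $-1$ on both $E_i[p]$, trace zero on $E_1[p]$, and non-zero trace on $E_2[p]$.

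\begin{proposition}\label{prop:seed}
There exist a character $\eta$ of $\Gal(K[\fr^\infty]/K)$ of $r$-power order which is ramified above $\fr$, an ideal $\fc$ such that $\eta$ factors through $K[\fc]$, and a finite set $S_0$ of primes of $F$ containing the divisors of $\fc$, with the following property. For $i=1,2$ and each finite set $\fm$ of inert primes outside $S_0$, there is a point $y_i(\fm)\in E_i(K[\fc\fm])$ such that:
\begin{itemize}
\item[i)] in $E_i(K[\fc])\otimes\Zp$, the trace of $y_i(\fm)$ is a unit multiple of $\prod_{\ell\in\fm}a_\ell(E_i)\cdot y_i(\emptyset)$;
\item[ii)] the $\eta$- and $\eta^{-1}$-components of $y_i(\emptyset)$ are non-zero.
\end{itemize}
\end{proposition}
\begin{proof}
Every classical newform of weight at least two admits base change to every totally real field \cite[Theorem~1.2]{Di15}. So $E_i/F$ corresponds to a non-CM cuspidal representation $\pi_i$ of parallel weight two and trivial central character.

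We use \cite[Theorem~1.5]{CV07} in the following form. Suppose that the conductor of $\pi_i$, the discriminant of $K/F$ and $\fr$ are pairwise coprime. Suppose also that the sum of $[F:\QQ]$ and the number of inert primes with odd conductor exponent is odd. Then, for all $a\gg0$, there is a ring class character $\eta_i$ of conductor $\fr^a$, trivial on the torsion subgroup of $\Gal(K[\fr^\infty]/K)$, with $L'(E_i/K,\eta_i,1)\neq0$.

The coprimality holds by construction. The parity condition follows from \eqref{eq:F}, because $[F:\QQ]$ is odd and conductor exponents do not change in unramified extensions. As $\fr$ has degree one, $\Gal(K[\fr^\infty]/K)$ modulo torsion is $\ZZ_r$. So, for a common large $a$, the characters $\eta_1^{\pm1}$ and $\eta_2^{\pm1}$ are all Galois conjugate. Let $\eta$ be one of them.

By the Gross--Zagier formula \cite[Theorems~1.2 and~1.3]{YZZ13}, there are a Shimura curve over $F$, a Hecke equivariant map from it to $E_i$, and a point with CM by $K$ whose image $y_i(\emptyset)$ has non-zero $\eta_i$-component. The central character is trivial, so we may divide the curve by the centre. The CM points are then defined over ring class fields. Conjugating the character gives (ii).

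The points $y_i(\fm)$ come from the usual Hecke translates (cf.~\cite[\S4]{Ne07}). Indeed, for almost all inert $\ell$, the group $\FF_\lambda^\times/\FF_\ell^\times$ permutes simply transitively the $N\ell+1$ Hecke neighbours of a CM point of conductor prime to $\ell$. Together with \eqref{eq:rcf}, this gives (i).
\end{proof}

Let $K_\eta$ be the field cut out by $\eta$. It is dihedral over $F$. Since $r>p+1$, the groups $G_{K_\eta}$ and $G_\QQ$ have the same image in $\Aut(T_1)\times\Aut(T_2)$. This image contains $(-1,1)$ and $(1,-1)$, as one sees by taking prime-to-$p$ parts of lifts from the residual image. Fix $\epsilon_1,\epsilon_2\in G_{K_\eta}$ which act as $(-1,1)$ and $(1,-1)$ respectively.

\subsection{Galois modules}\label{ss:mod}
Let $\zeta\in\overline\QQ_p$ generate the image of $\eta$. Put $\cO=\Zp[\zeta+\zeta^{-1}]$, $\cO'=\Zp[\zeta]$ and $\FF=\cO/p$. Both rings are unramified over $\Zp$. The group $\Gal(K_\eta/F)$ acts on
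\[
\varrho=\cO[X]/(X^2-(\zeta+\zeta^{-1})X+1)
\]
through multiplication by $X$ and the involution $X\mapsto X^{-1}$. The norm form gives a perfect invariant symmetric pairing $(\ ,\ )$ on $\varrho$. Moreover, $\varrho\otimes\cO'$ is induced from $\eta$, and also from $\eta^{-1}$.

Fix $N\geq1$ and put
\[
A_i=(T_i\otimes\varrho)/p^N,\qquad \bar A_i=A_i/p\simeq A_i[p],\qquad M=(\TT\otimes\cO)/p^N.
\]
The pairing on $\varrho$ induces a pairing $A_1\times A_2\to M$. For an $\cO/p^N$-module $Y$ with Galois action, put $Y^*=\Hom_\cO(Y,\cO/p^N(1))$. The Weil pairing gives $A_i^*=A_i$. We will use the following facts.
\begin{itemize}
\item[(a)] The map $\Zp[G_F]\to\End_\cO(A_i)$ is onto. Indeed, $G_{K_\eta}$ generates $\End(T_i)$, and the dihedral group generates $\End_\cO(\varrho)$ over $\Zp$. So the $G_F$-stable subgroups of $A_i$ are the $p^jA_i$, and its equivariant additive endomorphisms are the scalars in $\cO$. The same holds for $\bar A_i$.
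\item[(b)] The element $\epsilon_i$ acts as $-1$ on $A_i$, $M$ and $M^*$, and as $+1$ on $A_{3-i}$.
\item[(c)] The $\FF[G_F]$-module $M^*[p]$ is irreducible.
\end{itemize}

For a finite set $\Sigma\supset S$ of primes of $F$, let $K_\Sigma$ be the maximal extension of $K$ unramified outside $\Sigma$. Put $G_{K,\Sigma}=\Gal(K_\Sigma/K)$ and $G_\Sigma=\Gal(K_\Sigma/F)$. As $p$ is odd, the cohomology of $G_\Sigma$ is the $\Gal(K/F)$-invariant part of that of $G_{K,\Sigma}$. Hence Poitou--Tate duality holds for $G_\Sigma$, with local terms $H^*(F_v,-)$ for $v\in\Sigma$. Likewise, $H^2(G_S,M)=H^2(U_F,M)$.

\section{Selmer groups}\label{sec:sel}

In this section we introduce one family of auxiliary primes for each curve, and use them to make the Selmer groups cyclic.

\subsection{Auxiliary primes}\label{ss:primes}

\begin{lemma}
For $i=1,2$, there is $g_i\in G_F\smallsetminus G_K$ which acts as $-1$ on $\mu_{p^\infty}$, whose trace on $T_i$ is a non-zero multiple of $p^{2N}$, and whose trace on $T_{3-i}$ is a unit.
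\end{lemma}
\begin{proof}
By \Hyp, some element has the required determinant and traces modulo $p$. Its prime-to-$p$ part still has this property, and acts on $T_i$ as $\mathrm{diag}(1,-1)$ in a suitable basis. By Serre's open image theorem, there is an element acting trivially on $E_{3-i}[p]$ and as $\mathrm{diag}(u,u^{-1})$ on $T_i$, with $1\neq u\equiv1\bmod p^{2N}$. Take the product of the two. By linear disjointness, we may choose it outside $G_K$.
\end{proof}

From now on put $\eta_1=\eta$, $\eta_2=\eta^{-1}$ and $\cT_i=T_i\otimes\cO'(\eta_i)$. For a finite abelian $p$-extension $L/K$, put
\[
\cP_i(L)=\bigl(E_i(LK_\eta)\otimes\cO'(\eta_i)\bigr)^{\Gal(LK_\eta/L)}\subset H^1(L,\cT_i).
\]
This is a free $\cO'$-module, and $\cP_i(L)^{\Gal(L/K)}=\cP_i(K)$. Let $w_i\in\cP_i(K)$ be the projection of the trace of $y_i(\emptyset)$ to $K_\eta$. It is non-zero by Proposition~\ref{prop:seed}. Fix the following constants:
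\begin{itemize}
\item an integer $e_0$ with $w_i\notin p^{e_0+1}\cP_i(K)$ for $i=1,2$;
\item the maximum $e_1$ of the $p$-adic valuations of the traces of $g_i$ on $T_i$;
\item $t=2+\sum_i\dim_\FF H^1(G_{S\cup\{\fr\}},\bar A_i)$;
\item $B=e_0+2te_1$ and $m=N(2B+1)$.
\end{itemize}
Note that $m>e_1\geq2N$. Put $\Omega_0=K_\eta(E_1[p^m],E_2[p^m])$.

\begin{defn}
Let $\cL_i$ be the set of primes $\ell\notin S\cup S_0$ of $F$ which are unramified in $\Omega_0$ and whose Frobenius in $\Gal(\Omega_0/F)$ is conjugate to $g_i$.
\end{defn}

The sets $\cL_1$ and $\cL_2$ are disjoint. A prime $\ell\in\cL_i$ is inert in $K$ and satisfies $p^m\mid N\ell+1$. Both $a_\ell(E_1)$ and $a_\ell(E_2)$ have valuation at most $e_1$. By Cayley--Hamilton, $G_{K_\lambda}$ acts trivially on $(T_i\otimes\varrho)/p^{2N}$.

\begin{lemma}\label{lem:acyclic}\leavevmode
\begin{itemize}
\item[i)] For $\ell\in\cL_i$, the local cohomology of $A_{3-i}$, $M$ and $M^*$ vanishes in all degrees, over both $F_\ell$ and $K_\lambda$. The same holds for $A_1$ and $A_2$ at $\fr$.
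\item[ii)] Suppose that $\Sigma\smallsetminus S\subset\{\fr\}\cup\cL_1\cup\cL_2$. Then inflation gives isomorphisms $H^2(G_{K,S},M)\simeq H^2(G_{K,\Sigma},M)$ and $H^2(G_S,M)\simeq H^2(G_\Sigma,M)$. Moreover, $H^2(F_v,M)=0$ for $v\in\Sigma\smallsetminus S$.
\end{itemize}
\end{lemma}
\begin{proof}
A $2\times2$ matrix over $\FF_p$ with determinant $-1$ and non-zero trace has no eigenvalue $\pm1$. So the Frobenius at $\lambda$ has no eigenvalue $1$ on the reductions of the three modules in (i), or on their duals. At $\fr$, inertia has no invariants on $A_i=A_i^*$. Part (i) follows from local duality and the Euler characteristic formula.

At a prime of $K$ above $\Sigma\smallsetminus S$, the Frobenius has no common eigenvalue on $E_1[p]$ and $E_2[p]$. So the cohomology of the residue field with values in $M(-1)=\Hom(T_1,T_2)\otimes\cO/p^N$ vanishes. Part (ii) follows from the Gysin sequence and its local analogue.
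\end{proof}

We use (ii) to regard all the cup products below as elements of $H^2(U_F,M)$.

\subsection{Local conditions}
Let $A$ be $A_i$ or $\bar A_i$, and let $p^j$ be its exponent.

For $v\in S$, the group $G_{K_v}$ acts trivially on $\varrho$. Let $H^1_f(F_v,A)$ consist of the classes whose restriction to $K_v$ lies in $(E_i(K_v)/p^j)\otimes\varrho$. It is isotropic for the local Tate pairing.

For $\ell\in\cL_i$, we have $H^1(F_\ell,A)=\Hom(K_\lambda^\times,A)^{\Gal(K_\lambda/F_\ell)}$. The \emph{transverse} subgroup $H^1_\trv(F_\ell,A)$ consists of the homomorphisms which vanish on $F_\ell^\times$. Since $p$ is odd and $p^m\mid N\ell+1$,
\[
H^1(F_\ell,A)=H^1_\ur(F_\ell,A)\oplus H^1_\trv(F_\ell,A).
\]
The summands are isomorphic to the two eigenspaces of $g_i$ on $A$, so each is free of rank two over $\cO/p^j$. Over $K_\lambda$, each consists of multiples of a single character, so each is isotropic. They are therefore in perfect duality.

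\begin{defn}
For a finite set $\fn\subset\cL_i$, let $\Sel_\fn(A)\subset H^1(G_{S\cup\{\fr\}\cup\fn},A)$ consist of the classes which lie in $H^1_f$ at the primes of $S$ and in $H^1_\trv$ at the primes of $\fn$. Put $s_i(\fn)=\dim_\FF\Sel_\fn(\bar A_i)$.
\end{defn}

Each local condition for $\bar A_i=A_i[p]$ is the preimage of the one for $A_i$, and $H^0(F,\bar A_i)=0$. Hence
\begin{equation}\label{eq:cart}
\Sel_\fn(A_i)[p]=\Sel_\fn(\bar A_i).
\end{equation}
Shapiro's lemma gives $H^1(G_\Sigma,A_i)\otimes_\cO\cO'=H^1(G_{K,\Sigma},\cT_i/p^N)$ for $\fr\in\Sigma$. Under this identification, the conditions defining $\Sel_\fn(A_i)\otimes\cO'$ are to be a Kummer class at $S$ and to vanish on $F_\ell^\times$ for $\ell\in\fn$.

\subsection{Rank lowering}\label{ss:lower}
We will apply the Chebotarev theorem as follows. Let $\Omega\supset\Omega_0$ be a finite Galois extension of $F$, and let $h\in G_\Omega$. Consider finitely many cocycles $x$, each with values in a finite module $Y$ on which $G_\Omega$ acts trivially. Then there are infinitely many $\ell\in\cL_i$ such that, for each $x$,
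\begin{equation}\label{eq:cheb}
x_\ell=x(g_ih)=x(g_i)+x(h)\quad\text{in}\quad H^1_\ur(F_\ell,Y)\simeq Y/(g_i-1)Y.
\end{equation}

\begin{lemma}\label{lem:lower}
Let $\fn\subset\cL_i$ be finite.
\begin{itemize}
\item[i)] If $s_i(\fn)\geq2$, there is $\ell\in\cL_i\smallsetminus\fn$ with $s_i(\fn\ell)=s_i(\fn)-2$.
\item[ii)] Suppose that $\Sel_\fn(\bar A_i)=\FF x$ with $x\neq0$. Then $x_\ell\neq0$ for infinitely many $\ell\in\cL_i\smallsetminus\fn$. For each such $\ell$, we have $s_i(\fn\ell)\leq1$, and localization at $\ell$ is injective on $\Sel_{\fn\ell}(A_i)$.
\end{itemize}
\end{lemma}
\begin{proof}
The element $\epsilon_i$ is central in $\Gal(\Omega_0/F)$ and acts as $-1$ on $\bar A_i$. So restriction to $\Omega_0$ is injective on $H^1(F,\bar A_i)$. By \S\ref{ss:mod}(a), any $j$ classes which are independent over $\FF$ then define a surjection $G_{\Omega_0}\to\bar A_i^{\,j}$. In view of \eqref{eq:cheb}, their localizations at $\ell$ can be prescribed arbitrarily.

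By global reciprocity and isotropy, the localizations of $\Sel_\fn(\bar A_i)$ and $\Sel_{\fn\ell}(\bar A_i)$ at $\ell$ are orthogonal. Moreover, the two localization maps have the same kernel. In (i), choose $\ell$ such that the first localization is all of $H^1_\ur$. The second is then zero, which proves (i). In (ii), the common kernel is zero, and the second localization lies in the line of $H^1_\trv$ orthogonal to $x_\ell$. Now use \eqref{eq:cart}.
\end{proof}

\section{Heegner points and core classes}\label{sec:heeg}

This section lifts generators of cyclic Selmer groups to points, and computes the cup product of the lifts.

\subsection{A cyclic extension}
Let $L/K$ be a cyclic $p$-extension of degree at least $p^N$, with group $G=\langle\gamma\rangle$. Let $\sigma$ generate the subgroup of order $p^N$. Put
\[
\Lambda=\cO'[G],\qquad\omega=\sigma-1,\qquad\nu=1+\sigma+\dots+\sigma^{p^N-1},\qquad R=\Lambda/\nu.
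\]
The ring $R$ is local and free over $\cO'$. Let $\aug:R\to R/(\gamma-1)=\cO'/p^N$ be the augmentation, and $N_G\in\Lambda$ the norm element.

\begin{proposition}\label{prop:L}
Let $\fm\subset\cL_1\cup\cL_2$ satisfy $1\leq\#\fm\leq2t$. There is a cyclic $p$-extension $L/K$ inside $K[\fm]$, of degree at least $p^N$, such that:
\begin{itemize}
\item[i)] $\sigma$ lies in the inertia group of every prime above $\fm$;
\item[ii)] $\cP_i(L)[\nu]$ is a faithful $R$-module for $i=1,2$.
\end{itemize}
\end{proposition}
\begin{proof}
By \eqref{eq:rcf}, there is a character of $\Gal(K[\fm]/K)$ of $p$-power order whose restriction to each inertia group above $\fm$ has order $p^m$. Let $\widetilde L$ be the field it cuts out, $p^{m'}$ its degree over $K$, and $\tilde\gamma$ a generator of its Galois group. Trace $y_i(\fm)$ to $\widetilde LK_\eta$ and project to obtain $y\in\cP_i(\widetilde L)$. By Proposition~\ref{prop:seed}, the norm of $y$ to $K$ is a unit multiple of $\prod_{\ell\in\fm}a_\ell(E_i)\cdot w_i$. Hence it does not lie in $p^{B+1}\cP_i(K)$.

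The cyclotomic polynomials $\Phi_{p^j}$ are irreducible over $\cO'$. Let $J_i$ be the set of $j\in[1,m']$ for which $\Phi_{p^j}(\tilde\gamma)$ is injective on $\cP_i(\widetilde L)$. Let $\Psi$ be the product of the $\Phi_{p^j}$ over the remaining $j\in[1,m']$. Then $(\tilde\gamma-1)\Psi(\tilde\gamma)$ kills $\cP_i(\widetilde L)$, so $\Psi(\tilde\gamma)y\in\cP_i(K)$. The norm of $y$ is therefore
\[
\prod_{j\in J_i}\Phi_{p^j}(1)\cdot\Psi(\tilde\gamma)y=p^{\#J_i}\,\Psi(\tilde\gamma)y.
\]
It follows that $\#J_i\leq B$.

Since $m=N(2B+1)$, the interval $(m'-m,m']$ contains $N$ consecutive integers $j-N+1,\dots,j$ outside $J_1\cup J_2$. Let $L$ be the subfield of degree $p^j$ over $K$. Its inertia groups above $\fm$ have order $p^{j-m'+m}\geq p^N$, which gives (i). Part (ii) holds because $\nu=\Phi_{p^{j-N+1}}(\gamma)\cdots\Phi_{p^j}(\gamma)$.
\end{proof}

\subsection{Freeness}
Let $\fm$ and $L$ be as above, and put $\Sigma=S\cup\{\fr\}\cup\fm$. Let $G_K$ act on $\Lambda$ by multiplication through $G$. Consider the exact sequences
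\[
0\to R\xrightarrow{\ \omega\ }\Lambda\to\Lambda/\omega\to0,\qquad 0\to\Lambda/\omega\xrightarrow{\ \nu\ }\Lambda\to R\to0.
\]
We have $H^0(L,\cT_i/p)=0$. So multiplication by $\omega$ and Shapiro's lemma give
\[
H^1(G_{K,\Sigma},\cT_i\otimes R)\simeq H^1(G_{K,\Sigma},\cT_i\otimes\Lambda)[\nu]=H^1(\Gal(K_\Sigma/L),\cT_i)[\nu].
\]
Let $\cM_i\subset H^1(G_{K,\Sigma},\cT_i\otimes R)$ correspond to $\cP_i(L)[\nu]$. It is a faithful $R$-module which is free over $\cO'$.

\begin{proposition}\label{prop:free}
Put $\fn=\fm\cap\cL_i$, and suppose that $s_i(\fn)\leq1$. Then $\cM_i$ is free of rank one over $R$, and $\Sel_\fn(A_i)$ is free of rank one over $\cO/p^N$. If $z_i$ generates $\cM_i$, then $\aug_*(z_i)$ generates $\Sel_\fn(A_i)\otimes\cO'$.
\end{proposition}
\begin{proof}
Drop the index $i$, and put $W=\cT\otimes R\otimes\Qp/\Zp$. Consider the natural map
\[
\kappa:\cM\otimes\Qp/\Zp\longrightarrow H^1(G_{K,\Sigma},W).
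\]
Composed with $\omega$ and Shapiro's isomorphism, it becomes the Kummer map on $\cP(L)[\nu]\otimes\Qp/\Zp$. As $\cP(L)[\nu]$ is saturated in $\cP(L)$, the map $\kappa$ is injective.

The module $(R\otimes\Qp/\Zp)^G$ is free of rank one over $\cO'/p^N$. It is generated by the element $\theta$ with $\omega\theta=p^{-N}N_G$. So $x\mapsto x\otimes\theta$ defines the first map of an exact sequence
\[
0\to\cT/p^N\xrightarrow{\ \iota\ }W\xrightarrow{\ \gamma-1\ }W\to0.
\]
Since $H^0(K,W)=0$, the map $\iota_*$ identifies $H^1(G_{K,\Sigma},\cT/p^N)$ with the kernel of $\gamma-1$ on $H^1(G_{K,\Sigma},W)$.

We claim that if $\iota_*x$ lies in the image of $\kappa$, then $x\in\Sel_\fn(A)\otimes\cO'$. By Lemma~\ref{lem:acyclic}, there is nothing to check at $\fr$ or at $\fm\smallsetminus\fn$. The image of $x$ in $H^1(L,\cT\otimes\Qp/\Zp)$ corresponds to $\omega\iota_*x$, so it is a Kummer class. The primes of $S$ split completely in $LK_\eta/K$. Hence $x$ is a Kummer class at these primes.

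Now let $\ell\in\fn$. The group $H^1(K_\lambda,\cT\otimes R\otimes\Qp)$ vanishes, because $\lambda\nmid p$ and $E$ has finite torsion over every local field. So $\iota_*x$ is trivial at $\lambda$. Thus $x_\lambda$ is represented by a cocycle $g\mapsto(g-1)w$, where $w\in W$ and $(\gamma-1)w$ is fixed by $G_{K_\lambda}$. Inertia acts trivially on $\cT$. By Proposition~\ref{prop:L}(i), the element $(\gamma-1)w$ is then fixed by $\sigma$. As it is killed by $\nu$, it is killed by $p^N$. Since $p^N\in(\gamma-1)R$, we obtain $p^{2N}w=0$. But $G_{K_\lambda}$ acts trivially on $\cT/p^{2N}$. So $x_\lambda$ factors through the decomposition group of $\lambda$ in $G$. As $L\subset K[\fm]$, it vanishes on $F_\ell^\times$. This proves the claim.

By the claim, $(\cM\otimes\Qp/\Zp)^G$ embeds in $\Sel_\fn(A)\otimes\cO'$. The latter is a cyclic $\cO'$-module by \eqref{eq:cart}. By duality and Nakayama's lemma, $\Hom_{\cO'}(\cM,\cO')$ is a cyclic $R$-module. It is faithful, hence free. The $\cO'$-algebra $R$ is monogenic, so $\Hom_{\cO'}(R,\cO')\simeq R$. Thus $\cM=Rz$ is free of rank one.

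Finally, $\kappa(\theta z)=\iota_*\aug_*(z)$. So $\aug_*(z)$ has order $p^N$ and lies in the cyclic $\cO'/p^N$-module $\Sel_\fn(A)\otimes\cO'$. It therefore generates this module.
\end{proof}

The proposition applies to any $\fn\subset\cL_i$ with $\#\fn\leq t$ and $s_i(\fn)\leq1$: take for $\fm$ the union of $\fn$ and one prime of $\cL_{3-i}$. In particular, $s_i(\fn)=1$ for such $\fn$.

\begin{defn}
A \emph{core set} for $A_i$ is a set $\fn\subset\cL_i$ with $1\leq\#\fn\leq t$ and $s_i(\fn)\leq1$. A \emph{core class} is a generator of $\Sel_\fn(A_i)$ for a core set $\fn$. Let $\cV_i\subset H^1(F,A_i)$ be the $\cO$-span of the core classes.
\end{defn}

There is a core set with fewer than $t$ elements. Indeed, $s_i(\emptyset)\leq t-2$, so Lemma~\ref{lem:lower}(i) gives $\fn$ with $\#\fn\leq t-2$ and $s_i(\fn)\leq1$. If $\fn$ is empty, apply Lemma~\ref{lem:lower}(ii) once. Note that a core class has order $p^N$, so its image in $H^1(F,A_i/p)$ is non-zero.

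\subsection{Cup products}
Call a class in $H^2(U_F,M)$ \emph{algebraic} if, after extending scalars to $\cO'$, it lies in the image of $\cA(F)\otimes\cO'$.

\begin{proposition}\label{prop:cup}
For $c_1\in\cV_1$ and $c_2\in\cV_2$, the class $c_1\cup c_2\in H^2(U_F,M)$ is algebraic.
\end{proposition}
\begin{proof}
By bilinearity, we may assume that $c_i$ is a core class, with core set $\fn_i$. Apply Propositions~\ref{prop:L} and~\ref{prop:free} with $\fm=\fn_1\cup\fn_2$. After scaling $z_i$ by a unit of $\cO'$, the class $c_i$ corresponds to $\aug_*(z_i)$. The pairing on $\varrho\otimes\cO'$ is induced from a perfect pairing between $\cO'(\eta)$ and $\cO'(\eta^{-1})$. So, up to a unit,
\begin{equation}\label{eq:cor}
c_1\cup c_2=\cor_{K/F}\bigl(\aug_*(z_1)\cup\aug_*(z_2)\bigr).
\end{equation}

Let $x\mapsto x^\#$ be the involution of $\Lambda$ which inverts group elements. Let $\langle x,y\rangle$ be the coefficient of $1$ in $xy^\#$. We have
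\[
\nu\equiv p^N+\binom{p^N}{2}\omega\pmod{\omega^2},
\]
and $p^N$ divides $\binom{p^N}{2}$ because $p$ is odd. As $N_G$ is a multiple of $\nu$, there is $\alpha\in\Lambda$ with $\alpha\omega\omega^\#\equiv N_G\bmod p^N$. For $x,y\in R$, we then have
\[
\langle\alpha\omega x,\omega y\rangle\equiv\aug(x)\,\aug(y)\pmod{p^N}.
\]
Let $P_1\in\cP_1(L)$ and $P_2\in\cP_2(L)$ correspond to $\alpha\omega z_1$ and $\omega z_2$. Under Shapiro's lemma, the cup product defined by $\langle\ ,\ \rangle$ is the corestriction of the cup product over $L$. Therefore
\[
\aug_*(z_1)\cup\aug_*(z_2)=\cor_{L/K}(P_1\cup P_2)=[K_\eta:K]^{-1}\cor_{LK_\eta/K}(\res P_1\cup\res P_2)
\]
in $H^2(G_{K,\Sigma},M\otimes\cO')$. The classes $\res P_i$ are $\cO'$-linear combinations of Kummer classes of points of $E_i(LK_\eta)$. Away from $\Sigma$, the trace along $U_{LK_\eta}\to U_K$ is the corestriction. So the right side is the inflation of the reduction of an element of $\cA(K)\otimes\cO'$. Inflation is an isomorphism by Lemma~\ref{lem:acyclic}(ii), and \eqref{eq:cor} completes the proof.
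\end{proof}

\section{The span of the core classes}\label{sec:span}

We now show that there are enough core classes to prove Theorem~\ref{thm:symbol}.

\subsection{An extension of Galois modules}
Write $A=A_1$ and $g=g_1$. Fix a core class $c$ for $A$ whose core set $\fn$ has fewer than $t$ elements. Fix also a core class $b$ for $A_2$, with core set $\fn_2$. Put $\Sigma=S\cup\{\fr\}\cup\fn\cup\fn_2$.

Through the map $A_2\to\Hom_\cO(A,M)$, the class $b$ defines an extension $Y$ of $G_\Sigma$-modules. We display it together with its dual:
\[
0\to M\to Y\to A\to0,\qquad 0\to A\to Y^*\to M^*\to0.
\]
We choose the sign so that the connecting map $H^1(A)\to H^2(M)$ is $a\mapsto a\cup b$. For $\ell\in\cL_1$, Lemma~\ref{lem:acyclic} identifies both $H^1(F_\ell,Y)$ and $H^1(F_\ell,Y^*)$ with $H^1(F_\ell,A)$. We also write $c$ for its image in $H^1(G_\Sigma,Y^*)$.

\begin{lemma}\label{lem:socle}
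Every non-zero $G_F$-stable subgroup of $Y^*$ contains $A[p]$.
\end{lemma}
\begin{proof}
The map $A_2\to\Hom_\cO(A,M)=\End(T_1)\otimes A_2$ is the inclusion of the scalars, which is split because $p$ is odd. As $b$ is non-zero modulo $p$, the extension $Y/p$ does not split. Neither does its dual $Y^*[p]$.

Suppose that $Z\neq A[p]$ is a simple $\FF_p[G_F]$-submodule of $Y^*[p]$. Then $Z$ embeds in $M^*[p]$. So $\epsilon_2$ acts as $-1$ on $Z$, and hence on its $\FF$-span. This span meets $A[p]$ trivially, by \S\ref{ss:mod}(b). It maps onto $M^*[p]$, by \S\ref{ss:mod}(c). This splits $Y^*[p]$, a contradiction.
\end{proof}

Call $\ell\in\cL_1\smallsetminus\Sigma$ \emph{good} if the localization $c_\ell$ is non-zero modulo $p$.

\begin{lemma}\label{lem:detect}
Let $y\in H^1(G_\Sigma,Y^*)$. If $y_\ell\in\cO c_\ell$ for every good $\ell$, then $y\in\cO c$.
\end{lemma}
\begin{proof}
Let $\Omega$ be the compositum of $\Omega_0$ and the field cut out by $Y$. The class $b$ embeds $\Gal(\Omega/\Omega_0)$ in $A_2$. Recall that $\epsilon_1$ is central in $\Gal(\Omega_0/F)$. It acts as $+1$ on $A_2$ and as $-1$ on $A$ and $M^*$. By inflation-restriction, $H^1(\Gal(\Omega/F),-)$ vanishes on $A$, $A/p$ and $M^*$, and so on $Y^*$. Thus restriction to $\Omega$ is injective on $H^1(F,-)$ for these modules. In particular, $c(G_\Omega)=A$ by \S\ref{ss:mod}(a).

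Put $Z=\{y(h):h\in G_\Omega,\ c(h)=0\}$, a $G_F$-stable subgroup of $Y^*$. Suppose that $Z\neq0$, so that $Z\supset A[p]$ by Lemma~\ref{lem:socle}. The module
\[
C=Y^*/(g-1)Y^*=A/(g-1)A
\]
is free of rank two over $\cO/p^N$, and $A[p]$ maps onto $C[p]$. Choose $h\in G_\Omega$ such that $c(gh)$ is non-zero in $C/p$. By varying $h$, we can keep $c(gh)$ fixed and change $y(gh)$ by any element of $C[p]$. Since $C[p]$ is not contained in the cyclic module $\cO c(gh)$, we can arrange that $y(gh)\notin\cO c(gh)$. By \eqref{eq:cheb}, this contradicts the hypothesis.

Hence $Z=0$. So $y=\varphi\circ c$ on $G_\Omega$, for an equivariant additive map $\varphi:A\to Y^*$. By \S\ref{ss:mod}(b), the image of $\varphi$ lies in $A$. By \S\ref{ss:mod}(a), the map $\varphi$ is a scalar. Thus $y\in\cO c$.
\end{proof}

\subsection{Solving for a cup product}

\begin{proposition}\label{prop:span}
Let $x_v\in H^1_f(F_v,A_1)$ for $v\in S$. Let $\psi\in H^2(U_F,M)$ satisfy $\psi_v=x_v\cup b_v$ for all $v\in S$. Then there is $a\in\cV_1$ such that $a\cup b=\psi$ and $a_v=x_v$ for all $v\in S$.
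\end{proposition}
\begin{proof}
Put $x_v=0$ for $v\in\Sigma\smallsetminus S$. The group $H^1(G_\Sigma,Y^*)$ is finite. So there is a non-empty finite set $\cQ$ of good primes such that Lemma~\ref{lem:detect} remains true with $\ell$ restricted to $\cQ$. Put $\Sigma'=\Sigma\cup\cQ$.

A class in $H^1(G_{\Sigma'},Y^*)$ which is trivial at $\cQ$ lies in $H^1(G_\Sigma,Y^*)$, hence in $\cO c$. It is then zero, since $c_\ell$ has order $p^N$ for $\ell\in\cQ$. By Poitou--Tate duality,
\begin{gather}
H^2(G_{\Sigma'},Y)\longrightarrow\bigoplus_{v\in\Sigma'}H^2(F_v,Y)\quad\text{is injective},\label{eq:inj}\\
H^1(G_{\Sigma'},Y)\longrightarrow\bigoplus_{v\in\Sigma}H^1(F_v,Y)\quad\text{is surjective}.\label{eq:surj}
\end{gather}
The image of $\psi$ in $H^2(G_{\Sigma'},Y)$ is locally trivial, by the hypothesis and Lemma~\ref{lem:acyclic}(ii). So \eqref{eq:inj} gives $u\in H^1(G_{\Sigma'},A)$ with $u\cup b=\psi$. For $v\in\Sigma$, the class $u_v-x_v$ has zero cup product with $b_v$, so it lifts to $H^1(F_v,Y)$. By \eqref{eq:surj}, we may assume that $u_v=x_v$ for all $v\in\Sigma$.

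It remains to move $u$ into $\cV_1$. For $w\in H^1(G_{\Sigma'},A)$, define a linear form on $H^1(G_\Sigma,Y^*)$ by
\[
\phi_w(y)=\sum_{\ell\in\cQ}\langle w_\ell,y_\ell\rangle_\ell\in\cO/p^N,
\]
where $\langle\ ,\ \rangle_\ell$ is the local Tate pairing. Global reciprocity and isotropy at $\Sigma$ give $\phi_u(c)=0$.

Let $\ell\in\cQ$. By Lemma~\ref{lem:lower}(ii), the set $\fn\ell$ is a core set. Let $c^{(\ell)}$ be a core class for it. By the same lemma, its localization at $\ell$ is an element of order $p^N$ in $H^1_\trv(F_\ell,A)$. By reciprocity, this element is orthogonal to $c_\ell$. So its orthogonal complement in $H^1_\ur(F_\ell,A)$ is exactly $\cO c_\ell$. As $c^{(\ell)}$ is unramified at the other primes of $\cQ$,
\[
\phi_{c^{(\ell)}}(y)=0\iff y_\ell\in\cO c_\ell.
\]
Hence the common kernel of the forms $\phi_{c^{(\ell)}}$ is $\cO c$, on which $\phi_u$ vanishes. By duality for finite $\cO/p^N$-modules, $\phi_u=\sum_\ell\beta_\ell\,\phi_{c^{(\ell)}}$ for some $\beta_\ell\in\cO$.

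Put $u'=u-\sum_\ell\beta_\ell c^{(\ell)}$, so that $\phi_{u'}=0$. By Poitou--Tate duality, there is a class in $H^1(G_{\Sigma'},Y)$ which is trivial at $\Sigma$ and agrees with $u'$ modulo unramified classes at $\cQ$. Let $u''$ be its image in $H^1(G_{\Sigma'},A)$. Then $u''\cup b=0$, and $u'-u''\in\Sel_\fn(A)=\cO c$. So
\[
a=u-u''\in\cO c+\sum_{\ell\in\cQ}\cO c^{(\ell)}\subset\cV_1
\]
has the required properties.
\end{proof}

Since $H^0(F,M^*)=0$, Poitou--Tate duality shows that
\begin{equation}\label{eq:H2surj}
H^2(U_F,M)\longrightarrow\bigoplus_{v\in S}H^2(F_v,M)\quad\text{is surjective}.
\end{equation}

\begin{corollary}\label{cor:span}\leavevmode
\begin{itemize}
\item[i)] For $i=1,2$, the map $\cV_i\to\bigoplus_{v\in S}H^1_f(F_v,A_i)$ is surjective.
\item[ii)] Every class in $H^2(U_F,M)$ which is trivial at all primes of $S$ is algebraic.
\end{itemize}
\end{corollary}
\begin{proof}
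Given $(x_v)$, a class $\psi$ as in Proposition~\ref{prop:span} exists by \eqref{eq:H2surj}. This proves (i) for $i=1$, and the case $i=2$ is symmetric. For (ii), take $x_v=0$ and apply Proposition~\ref{prop:cup}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:symbol}}
For each rational prime $v\in S$, place the points $P_v$ and $Q_v$ of \eqref{eq:local} on one factor $D_v$ of \eqref{eq:F}, and zero on the other factors. This defines $P_w\in E_1(F_w)$ and $Q_w\in E_2(F_w)$ for every prime $w$ of $F$ above $S$.

By \eqref{eq:H2surj}, there is $\psi\in H^2(U_F,M)$ with $\psi_w=\delta P_w\cup\delta Q_w$ for all these $w$. Let $\xi_N\in H^2(U,M)$ be the reduction of $\xi$. Then $\xi_N-\Tr_{F/\QQ}\psi$ is trivial at $S$. Recall that $p\nmid[F:\QQ]$. After adding $[F:\QQ]^{-1}\res(\xi_N-\Tr_{F/\QQ}\psi)$ to $\psi$, we may assume that $\Tr_{F/\QQ}\psi=\xi_N$.

The group $G_{F_w}$ acts on $\varrho$ through a reflection. Let $f_w$ generate the fixed line, so that $(f_w,f_w)$ is a unit. By Corollary~\ref{cor:span}(i), there are $c_1\in\cV_1$ and $c_2\in\cV_2$ with localizations
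\[
\delta P_w\otimes f_w\qquad\text{and}\qquad(f_w,f_w)^{-1}\,\delta Q_w\otimes f_w.
\]
The class $c_1\cup c_2$ is algebraic by Proposition~\ref{prop:cup}. The class $\psi-c_1\cup c_2$ is trivial at $S$, so it is algebraic by Corollary~\ref{cor:span}(ii). Hence $\psi$ is algebraic.

We have $\Tr_{F/\QQ}\cA(F)\subset\cA(\QQ)$ and $H^2(U,\TT/p^N)=H^2(U,\TT)/p^N$. As $\cO'$ is faithfully flat over $\Zp$, it follows that
\[
\xi\in\cA(\QQ)+p^NH^2(U,\TT).
\]
This holds for every $N$, and $H^2(U,\TT)$ is finitely generated over $\Zp$. Therefore $\xi\in\cA(\QQ)$.\qed

\section{One-cycles}\label{sec:cyc}

It remains to translate Theorem~\ref{thm:symbol} into geometry. In this section $S$ is again a set of rational primes.

\subsection{The K\"unneth decomposition}
Let $\pi:\cE_i\to U$ be the projection and $e$ the zero section. We have $\pi_*e_*=1$, $e^*\pi^*=1$ and $\pi_*\pi^*=0$. Also $e^*e_*=0$, since $\Pic U=0$. These maps give a decomposition
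\[
R\pi_*\Zp(1)[2]=\Zp\oplus T_i[1]\oplus\Zp(1)[2]
\]
which is compatible with base change.

Let $V$ be $U_L$ for a number field $L$, or the spectrum of a finite extension of some $\QQ_v$. Then $V$ has $p$-cohomological dimension at most two. So $H^{2d}(\cX_V,\Zp(d))$ equals
\begin{equation}\label{eq:kun}
\Zp\ \oplus\ \bigoplus_iH^1(V,T_i)\ \oplus\ \bigoplus_iH^2(V,\Zp(1))\ \oplus\ \bigoplus_{i<j}H^2(V,T_i\otimes T_j).
\end{equation}
On $\cE_i$, the zero section has class $(1,0,0)$. For a suitable choice of sign, a section $P$ over $V$ has class $(1,\delta P,\beta)$, where $\beta$ is the Chern class of $e^*\cO(P)$. In particular, $\beta=0$ if $\Pic V=0$. Push-forward along a finite flat map of bases commutes with cycle classes, and acts on each summand of \eqref{eq:kun} as the trace. Taking exterior products, we obtain the following.
\begin{itemize}
\item[(1)] Over $\QQ_v$, the class of a zero-cycle has components in $\delta E_i(\QQ_v)\subset H^1(\QQ_v,T_i)$. Its components in $H^2(\QQ_v,\Zp(1))$ vanish. Its $(i,j)$-component lies in the group $\cA(\QQ_v)$ for the pair $(E_i,E_j)$.
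\item[(2)] Over $U$ or $\QQ_v$, the cycle $[P]-[0]$ on the $i$-th axis has class $\delta P$.
\item[(3)] Let $P\in E_i(L)$ and $Q\in E_j(L)$. Consider the cycle $[(P,Q)]-[(P,0)]-[(0,Q)]+[(0,0)]$ on $\cX_{U_L}$, with the other coordinates zero. Its push-forward to $\cX$ has class $\pm\Tr_{L/\QQ}(\delta P\cup\delta Q)$.
\end{itemize}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\mathfrak{S}_i\subset H^1(U,T_i)$ consist of the classes which lie in $\delta E_i(\QQ_v)$ for all $v\in S$. It is the compact Selmer group, so there is an exact sequence
\[
0\to E_i(\QQ)\otimes\Zp\to\mathfrak{S}_i\to T_p\Sha(E_i)\to0.
\]
By (1) and (2), taking the $H^1$-components defines a surjection
\[
H_\loc(\cX)\longrightarrow\bigoplus_i\mathfrak{S}_i\longrightarrow\bigoplus_iT_p\Sha(E_i).
\]
The $H^1$-components of a one-cycle can be computed on the generic fibre, where they are Kummer classes of rational points. So $H_\alg(\cX)$ lies in the kernel.

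Conversely, take a class in the kernel. Subtract a multiple of the zero section and a $\Zp$-linear combination of cycles as in (2). We may then assume that the components in $\Zp$ and in each $H^1(U,T_i)$ vanish. The components in $H^2(U,\Zp(1))=T_p\mathrm{Br}(U)$ are trivial at $S$ by (1), so they vanish too. By (1) and Theorem~\ref{thm:symbol}, each $(i,j)$-component lies in the group $\cA(\QQ)$ for the pair $(E_i,E_j)$. It is algebraic by (3).\qed

\subsection{Proof of Theorem~\ref{thm:K3}}
Let $\widetilde\cX$ be the blow-up of $\cX$ along $\cZ=\cX[2]$. Since $2\in S$, the scheme $\cZ$ is finite \'etale over $U$, so it is a disjoint union of schemes $U_L$. The quotient map $f:\widetilde\cX\to\cY=\widetilde\cX/\{\pm1\}$ is finite and flat of degree two. The blow-up formulas
\[
H^4(\widetilde\cX,\Zp(2))=H^4(\cX,\Zp(2))\oplus H^2(\cZ,\Zp(1)),\qquad\CH_1(\widetilde\cX)=\CH_1(\cX)\oplus\Pic\cZ
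\]
are compatible with cycle classes and with restriction to $\QQ_v$.

Let $\xi\in H_\loc(\cY)$, and write $f^*\xi=(\xi',\xi'')$. Then $\xi'\in H_\loc(\cX)$. The class $\xi'$ is invariant under $[-1]$, which acts as $-1$ on each $H^1(U,T_i)$. So its $H^1$-components vanish, and $\xi'$ is algebraic by Theorem~\ref{thm:main}.

The class $\xi''$ is trivial at all primes above $S$, since $\Pic\cZ_{\QQ_v}=0$. By the Hasse principle for Brauer groups, it comes from $\Pic\cZ\otimes\Zp$. Hence $f^*\xi$ is algebraic, and so is $\xi=\frac12f_*f^*\xi$.\qed

\end{document}
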